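# Spreading and scattering of low-frequency vibrations in disordered lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study scalar vibrations of a lattice with independent random springs, in dimension $d\ge2$ and at any finite contrast between the springs. We prove that, with high probability, every mode of small frequency $\omega$ spreads over a length $\omega^{-(d+1)}$, or over the whole sample if that is smaller, up to an arbitrarily small loss in the exponent. The best earlier exponent was $d/2+1$. In large samples most modes spread further still, by a power of $\omega$. We also prove that a long plane wave has a Lorentzian line. Its half-width is $\chi^2v|k|^3/16$ in two dimensions and $\chi^2v|k|^4/24\pi$ in three, where $v$ is the sound speed and $\chi$ measures the sample-to-sample fluctuation of the stiffness. No expansion in the strength of the disorder is made.

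PACS numbers: 63.50.-x, 63.20.Pw

## I. Introduction

Disorder scatters waves and can trap them. For electrons both effects now have an extensive rigorous theory. Much less has been proved for vibrations, although their scattering governs the attenuation of sound and the conduction of heat in glasses.

Galanti and Olami [1] approached the problem by diagonalizing lattices with two kinds of springs. They reported that the low-frequency modes are extended, even in two dimensions. They also fitted the Fourier transforms of the modes to Lorentzians. The widths scaled as $\omega^{1.7}$ in two dimensions and $\omega^{3.5\pm0.5}$ in three, and they expected this regime to continue to zero frequency. The first exponent conflicts with Rayleigh's law $\omega^{d+1}$.

Field theory predicts instead that two-dimensional modes are localized on an exponentially large length [2]. Later work on related models favors localization in two dimensions [3] and an ordinary Anderson transition in three [4]. None of these statements is a theorem.

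Here we prove three results for a class of models that includes those of Ref. [1].

1. All low-frequency modes extend essentially to the mean free path $\omega^{-(d+1)}$, and their participation ratios are correspondingly large (Theorem 1).
2. Most modes extend beyond the mean free path by a power of $\omega$ (Theorem 2).
3. The line of a long wave is Lorentzian and obeys Rayleigh's law, with an exact prefactor (Theorem 3).

We do not decide whether the modes of the infinite lattice are ultimately localized.

Section II reviews the rigorous background and Section III defines the model. Section IV treats the eigenvectors and Section V the scattering. The proofs are in Appendices A–D.

## II. Localization of electrons and of sound

For an electron in a weak random potential, the mean free path is essentially a lower bound on the localization length [5], and the motion on somewhat longer scales is diffusive [6,7]. Recent preprints announce delocalization for weak potentials in $d\ge3$ and pure point spectrum in $d=2$ [8]. These works concern independent site potentials. For vibrations, a kinetic equation has been derived in the limit of weak mass disorder [9].

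Random springs of fixed contrast have no small coupling constant. The strain is strongly distorted on the lattice scale however long the wave is, and rigorous work has therefore relied on homogenization. The strongest bound on eigenvectors that we know is due to Duerinckx and Gloria [10], who treat the continuum operator. They show that a mode of small frequency has width at least $\omega^{\epsilon-(d/2+1)}$. Their proof uses effective wave equations, which are established at best for times $t\ll\omega^{-(d/2+1)}$ [11]. They suggest that diffusion should give better bounds, and leave this open.

Our route is to map the spring problem exactly onto one whose random part is of order $\omega^{d/2}$, with the strong local distortion already included. We then follow the strategy of Black, Drogin and Hernández [7] for weak potentials. It combines matrix concentration, Fourier restriction, and self-consistent equations of the kind used in Ref. [12]. The new steps are the reduction itself, a decoupling argument for the nonlinear and nonlocal disorder that it produces, and the identification of the scattering rate.

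## III. Model

### A. Vibrations

Unit masses sit on $\mathbb Z^d$, $d\ge2$, or on a periodic box of side $L$. The spring constants $K_e$ of the nearest-neighbor bonds are independent and identically distributed in $[\alpha,1]$, with $\alpha>0$. Their law is arbitrary but not concentrated at one point. The dynamical matrix is

$$(H\psi)(x)=(\nabla^*K\nabla\psi)(x)=\sum_{y\sim x}K_{xy}\,[\psi(x)-\psi(y)].$$

A mode of frequency $\omega$ is a real normalized solution of $H\psi=\omega^2\psi$. Its participation ratio is $I^4=1/\sum_x\psi(x)^4$. We write $\mathbb E$ for the disorder average, $G(z)=(H-z)^{-1}$, and

$$\ell=\omega^{-(d+1)},\qquad \ell_L=\min(\ell,L).$$

### B. Effective Stiffness

For $\xi\in\mathbb R^d$ let $\xi_e$ be its component along the bond $e$. The stiffness tensor of a box is defined by

$$\xi\cdot\mathcal K_L\xi=\min_{\phi\ \rm periodic}L^{-d}\sum_eK_e(\xi_e+\nabla_e\phi)^2 .$$

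Let $F^L_\xi=\xi+\nabla\phi$ be the minimizing strain. Its counterpart $F_\xi$ on $\mathbb Z^d$ is the unique square-integrable stationary gradient field with mean $\xi$ and $\nabla^*KF_\xi=0$. As $L\to\infty$, $\mathcal K_L$ tends to $v^2$ times the identity, where $v\ge\sqrt\alpha$ is the sound speed [13,14]. We measure its fluctuations by

$$\chi^2=\frac1{d\,v^4}\lim_{L\to\infty}L^d\,\mathbb E\,{\rm tr}\,(\mathcal K_L-\mathbb E\mathcal K_L)^2 .\tag{1}$$

The limit exists and is positive (Lemma 1).

## IV. Extent of the eigenvectors

### A. All Modes

Put $\theta=3/2$ for $d=2$ and $\theta=2$ for $d\ge3$.

**Theorem 1.** *Fix $\epsilon>0$ and $n_0<\infty$. Let $\omega$ be small enough and $\omega^{-1-\epsilon}\le L\le\omega^{-n_0}$. With probability at least $1-\omega^{n_0}$, every mode of the box with eigenvalue in $[\omega^2/2,2\omega^2]$ satisfies*

$$\sum_{|y-x|\le r}\psi(y)^2\le\omega^{-\epsilon}\,\frac r{\ell_L}\qquad\text{for all }x\text{ and all }r\ge1/\omega,\tag{2}$$

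$$I^4\ge\omega^{\epsilon-d}\,(\omega\ell_L)^\theta .\tag{3}$$

*On $\mathbb Z^d$, almost surely, every square-summable mode of sufficiently small frequency $\omega$ satisfies (2) with $x=0$ and $\ell_L=\ell$.*

### B. Typical Modes

In one dimension the localization length is of the order of the mean free path. In higher dimensions the two lengths separate.

**Theorem 2.** *Let $\omega$ be small enough and $L\ge\omega^{-11d}$, and take any orthonormal basis of modes. Among those of frequency at most $\omega$, the expected fraction having at least half their weight in some ball of radius $\omega^{-1/400}\ell$ is at most $\omega^{1/400}$.*

There is no upper limit on $L$, and we have not optimized the exponent $1/400$. The proof bounds the averaged intensity by a diffusion pole, Eq. (D1).

### C. Two and Three Dimensions

For $L\ge\ell$, and up to factors $\omega^\epsilon$, the lower bounds compare as follows.

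| | Width, Ref. [10] | Width, Theorem 1 | $I^4$, Theorem 1 |
|---|---|---|---|
| $d=2$ | $\omega^{-2}$ | $\omega^{-3}$ | $\omega^{-5}$ |
| $d=3$ | $\omega^{-5/2}$ | $\omega^{-4}$ | $\omega^{-9}$ |

In a given large box, the modes with $L^{-1+\epsilon}\le\omega\le L^{-1/(d+1)}$ have linear extent at least $L^{1-\epsilon}$. There are of order $L^{4/3}$ of them in two dimensions and $L^{9/4}$ in three. A two-dimensional sample therefore shows many modes that span it, as in Ref. [1], whatever the nature of the spectrum of the infinite lattice.

## V. Scattering and line shape

### A. Plane Waves

On $\mathbb Z^d$ the frequency distribution of a plane wave is the probability measure $\mu_k$ on $[0,\infty)$ defined by

$$g(k,z):=\sum_xe^{ik\cdot x}\,\mathbb E\,G_{0x}(z)=\int\frac{\mu_k(d\omega')}{\omega'^2-z}.$$

Apart from thermal and kinematic factors, it is the one-phonon structure factor.

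**Theorem 3.** *Let $|\mathbb B^d|$ be the volume of the unit ball, and put*

$$\Gamma(k)=\frac{\pi|\mathbb B^d|}{4(2\pi)^d}\,\chi^2\,v\,|k|^{d+1}.\tag{4}$$

*There is a function $\Omega(k)=v|k|(1+o(1))$ such that, as $k\to0$, the law of $y=(\omega'-\Omega(k))/\Gamma(k)$ under $\mu_k$ converges weakly to $dy/\pi(1+y^2)$.*

The numerical factor in (4) is $1/16$ for $d=2$ and $1/24\pi$ for $d=3$.

### B. Wave Packets

Let $u(t)=e^{-it\sqrt H}u_0$, where $u_0$ is deterministic, normalized, and built from wave vectors $|k|\le\omega$. The average of $e^{-it\sqrt H}$ is the Fourier multiplier $\int e^{-it\omega'}\mu_k(d\omega')$. By Theorem 3 this equals $e^{-i\Omega t-\Gamma t}+o(1)$ as $\omega\to0$, uniformly for $0\le t\le C\ell$. Since $\|u(t)\|=1$,

$$\mathbb E\,\|u(t)-\mathbb Eu(t)\|^2=\int\frac{dk}{(2\pi)^d}\,|\hat u_0(k)|^2\left(1-e^{-2\Gamma(k)t}\right)+o(1).$$

A homogeneous medium with dispersion $\Omega(k)$ thus describes the wave in mean square for all $t\ll\omega^{-(d+1)}$. For packets with $|k|\asymp\omega$, every deterministic description fails at $t\asymp\omega^{-(d+1)}$. This is the sharp time scale for homogenization.

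### C. Relation to Simulations and to Glasses

Equations (C5) and (C7) hold uniformly in $k$. They show that the width in $|k|$ at fixed frequency, which is the quantity fitted in Ref. [1], is $\Gamma/v$. The limiting exponents are therefore exactly 3 and 4. The exponent $1.7$ cannot persist to zero frequency.

Fluctuating elasticity theory predicts Rayleigh damping proportional to the variance of the moduli [15]. Kapteijns *et al.* [16] observed this in model glasses, using sample-to-sample fluctuations. They asked whether the coefficient is universal and how it depends on $d$. Equation (4) answers both questions for scalar spring lattices. The variance that enters is that of the whole relaxed tensor $\mathcal K_L$, including its off-diagonal entries.

## VI. Conclusions

At low frequency a lattice of random springs scatters weakly, whatever the contrast. Two static quantities, $v$ and $\chi$, determine the width of its lines. Its modes extend essentially to the mean free path, and most of them extend further.

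These lengths are powers of $1/\omega$. The predicted localization length is exponentially large in two dimensions and infinite in three, and proving either prediction remains open for this model. We have also not treated vector displacements or frequencies near the boson peak.

## Appendix A: Reduction to Weak Disorder

### 1. Conventions and quoted results

Constants $c,C$ do not depend on $\omega$ or $L$. Unless stated otherwise, boxes satisfy $\omega^{-1-\epsilon}\le L\le\omega^{-n_0}$.

*Negligible* means $O(\omega^n)$ for every $n$. We write $X\prec Y$ if, for every $\epsilon'>0$, the event $|X|>\omega^{-\epsilon'}Y$ has negligible probability, uniformly in all indices. Our random quantities are bounded by powers of $1/\omega$, so a deterministic bound of this kind passes to moments and conditional averages.

Let $K'$ be an independent copy of $K$. A superscript $e$ means that $K_e$ is replaced by $K'_e$. Order the bonds lexicographically by base point and then by direction, and let $\mathcal F_e$ be generated by the springs up to and including $e$. The bonds based at the origin are $e_1,\dots,e_d$.

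We use six known results.

**(F1)** For all spring constants in $[\alpha,1]$, $0\le (e^{-tH})_{xy}\le C(1+t)^{-d/2}e^{-c|x-y|/\sqrt{1+t}}$ [17].

**(F2)** Let $g_e$ be the gradient across $e$ of the static Green function, so that $Hg_e=\nabla^*1_e$. For every finite $n$, the $L^n$ norms of $g_e(y)$ and $\nabla g_e(y)$ are at most $C_n(1+|y-e|)^{1-d}$ and $C_n(1+|y-e|)^{-d}$ respectively [18].

**(F3)** For boxes centered at $e$, $F^L_\xi(e)\to F_\xi(e)$ in $L^n$ for every finite $n$ [14].

**(F4)** Let $X$ be a bounded Hermitian matrix function of finitely many springs, and $\mathcal V=\frac12\sum_e\mathbb E[(X-X^e)^2|K]$. Then $\mathbb E\,{\rm tr}(X-\mathbb EX)^{2n}\le(4n-2)^n\,\mathbb E\,{\rm tr}\,\mathcal V^n$ for integers $n\ge1$ [19]. For complex symmetric $X$ of polynomial size, Hermitian dilation and large $n$ give

$$\Big\|\sum_e(X-X^e)(X-X^e)^*\Big\|\prec Y^2\quad\Longrightarrow\quad\|X-\mathbb EX\|\prec Y\qquad(Y\text{ deterministic}).$$

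**(F5)** Fourier extension from a compact smooth hypersurface of nonzero Gaussian curvature maps $L^2$ to $L^n(\mathbb R^d)$ for $n\ge2(d+1)/(d-1)$. The bound is uniform over surfaces smoothly close to a sphere (Stein–Tomas [20]).

**(F6)** For $0<\eta={\rm Im}\,z\le1$, $|G_{xy}(z)|\le C\eta^{-1}e^{-c\eta|x-y|}$ (Combes–Thomas [21]).

### 2. Fluctuations of the stiffness

The following martingale formula is of the type found in Ref. [22].

**Lemma 1.** *As $L\to\infty$, $L^d\,{\rm Var}(\xi\cdot\mathcal K_L\zeta)$ tends to*

$$Q(\xi,\zeta)=\sum_{e\in\{e_1,\dots,e_d\}}\mathbb E\Big(\mathbb E\big[(K_e-K_e')F_\xi(e)F^e_\zeta(e)\,\big|\,\mathcal F_e\big]\Big)^2 .$$

*Moreover $\chi>0$, and the average over the direction of $\zeta$ is*

$$\langle Q(\xi,\zeta)\rangle=d^{-1}\chi^2v^4|\xi|^2|\zeta|^2 .\tag{A1}$$

*Proof.* Equilibrium stresses are orthogonal to periodic gradients. Hence

$$L^d\,\xi\cdot(\mathcal K_L-\mathcal K_L^e)\zeta=(K_e-K'_e)F^L_\xi(e)F^{L,e}_\zeta(e).$$

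Sum the variances of the martingale increments. By (F3), $F^L(e)$ and $F(e)$ are approximated in $L^4$ by the same function of finitely many nearby springs. Away from the boundary the orders in the box and in $\mathbb Z^d$ agree, so the limit is $Q$. Cubic symmetry makes $\mathbb E(\mathcal K_L-\mathbb E\mathcal K_L)^2$ a scalar matrix, which gives (A1).

Changing one spring multiplies its strain by $1+(K_e-K'_e)\varrho$, where $\varrho\in[0,1/K'_e]$ is the effective resistance across it. This factor lies in $[\alpha,1/\alpha]$, so the sign of $F_\xi(e)$ does not depend on $K_e$. For $\xi$ along $e$ we have $\mathbb EF_\xi(e)\ne0$. Exchanging $K_e$ and $K'_e$ then gives

$$\mathbb E\big[K_e(K_e-K'_e)F_\xi(e)F_\xi^e(e)\big]=\tfrac12\mathbb E\big[(K_e-K'_e)^2F_\xi(e)F^e_\xi(e)\big]>0 .$$

Thus $Q(\xi,\xi)>0$, and so $\chi>0$. ∎

### 3. The reduced operator

Fix a smooth radial function $0\le w\le2$ of compact support, with $w(\xi)=2$ for $|\xi|\le\pi/\sqrt\alpha$. Let $\Phi$ be the Fourier multiplier $\omega\,w(k/\omega)$. Let $P$ project onto a ball $|k|\le C\omega$ containing its support. In a box, $\int_q$ denotes $L^{-d}$ times the sum over the allowed wave vectors in this ball.

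Since $H\ge\alpha\nabla^*\nabla$, we have $H+\Phi^2\ge4\omega^2$. For $|z|\le3\omega^2$ it follows that

$${\rm Re}\,\langle u,(H+\Phi^2-z)u\rangle\ge c\,\|u\|_*^2,\qquad\|u\|_*^2=\omega^2\|u\|^2+\|\nabla u\|^2 .\tag{A2}$$

Define

$$\mathcal G=(H+\Phi^2-z)^{-1},\qquad B=\Phi\mathcal G\Phi,\qquad R=P+\Phi G\Phi,\qquad u_e=\Phi\mathcal G\nabla^*1_e .$$

The three operators are complex symmetric. From $G=\mathcal G+G\Phi^2\mathcal G$ we obtain the Birman–Schwinger identity

$$R\,(1-B)=P.\tag{A3}$$

For any fixed $N>d$ put $m(x)=\omega^d(1+\omega|x|)^{-N}$ and $m_e(x)=m(x-e)$. Note that $\sum_xm(x)\le C$.

**Lemma 2.** *Let $|z|\le3\omega^2$.*

*(a) For every configuration, $|\omega(\mathcal G\Phi)_{yx}|+|B_{yx}|\le Cm(y-x)$ and $|u_e(x)|\le C\omega^{-d/2}m_e(x)$.*

*(b) If two configurations agree within distance $r$ of $x$, their values of $B_{yx}$ and of $u_e(x)$ differ by at most $C_n(1+\omega r)^{-n}$, for every $n$.*

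*(c) For every finite $n$, the $L^n$ norm of $u_e(x)$ is at most $C_nm_e(x)$.*

*Proof.* We work first on $\mathbb Z^d$. Let $\phi$ be bounded with $|\nabla\phi|\le\omega$. Its $n$-fold commutators with $\nabla$ and $\Phi^2$ have norms $O(\omega^n)$ and $O(\omega^2)$. Its iterated commutators with $H+\Phi^2$ are therefore bounded forms for $\|\cdot\|_*$. By (A2), those with $\omega^2\mathcal G$ and $\omega\nabla\mathcal G$ are bounded operators. Now take $\phi/\omega$ to be the distance to a set, truncated at $r$. This shows that the blocks of these two operators between sets at distance $r$ have norm at most $C_n(1+\omega r)^{-n}$.

Put $U=\mathcal G\Phi1_x$, so that $u_e(x)=\nabla_eU$ and $B_{yx}=(\Phi U)(y)$. Since $|\Phi_{yx}|\le C\omega\,m(y-x)$, the $\ell^2$ norms on the ball of radius $3/\omega$ about any $y$ satisfy

$$\omega\|U\|+\|\nabla U\|\le C\omega^{-d/2}m(y-x).\tag{A4}$$

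Hence $f=(H-z)U=\Phi1_x-\Phi^2U$ obeys $|f|\le C\omega\,m(\cdot-x)$. Apply (F1) to

$$U=e^{-t(H-z)}U+\int_0^te^{-t'(H-z)}f\,dt',\qquad t=\omega^{-2}.$$

This gives $|U|\le C\omega^{-1}m(\cdot-x)$, and so $|HU|\le C\omega\,m(\cdot-x)$. Together with (A4), it proves (a).

Part (b) follows from $\tilde U-U=\tilde{\mathcal G}\nabla^*(K-\tilde K)\nabla U$, with (A2) and (A4).

For (c), let $\vartheta$ be a cutoff equal to 1 within $1/\omega$ of $e$ and to 0 beyond $2/\omega$, with $|\nabla\vartheta|\le C\omega$. Summation by parts gives $\nabla_eU=\sum g_e\,H(\vartheta U)$, that is,

$$\nabla_eU=\sum_yg_e\vartheta\,HU+\sum_{\{y,y'\}}K_{yy'}[\vartheta(y)-\vartheta(y')]\,[g_e(y)U(y')-g_e(y')U(y)].$$

By (F2), the first sum has $L^n$ norm at most $C\omega^{-1}\cdot\omega\,m_e(x)$. The second runs over an annulus, on which the $\ell^2$ norms of $g_e$ and $\nabla g_e$ are $O(\omega^{d/2-1})$ and $O(\omega^{d/2})$ in $L^n$. By (A4) and Cauchy–Schwarz, it too is at most $Cm_e(x)$.

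For a box, extend the springs periodically and periodize the kernels. The proof of (c) uses $g_e$ only for the springs near $e$, so we may take $g_e$ from an independent extension of those springs to $\mathbb Z^d$. ∎

The effect of one spring has rank one:

$$D_e:=B-B^e=(K'_e-K_e)\,u_e(u_e^e)^{T}.$$

Put $V=B-\mathbb EB=\sum_eV_e$, where $V_e=\mathbb E[D_e|\mathcal F_e]$. By Lemma 2(c),

$$\|D_e(x,y)\|_{L^n}+\|V_e(x,y)\|_{L^n}\le C_n\,m_e(x)m_e(y).\tag{A5}$$

In a box, (F4) then gives $V_{xy}\prec\omega^{3d/2}$.

### 4. The low-frequency limit

On $\mathbb Z^d$, let $b(k,z)$ be the multiplier of $\mathbb EB$, and let $\hat V_e(k,q)=\sum_{x,y}e^{-ik\cdot x}V_e(x,y)e^{iq\cdot y}$. At real $z=\omega^2s$, with $s\in[\frac12,2]$, define

$$S(k,q)=\sum_j\mathbb E|\hat V_{e_j}(k,q)|^2,$$

$$\beta(\xi)=\frac{w(\xi)}{v^2|\xi|^2+w(\xi)^2-s},\qquad h_0(\xi)=\frac{v^2|\xi|^2-s}{v^2|\xi|^2+w(\xi)^2-s}.$$

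**Lemma 3.** *As $\omega\to0$, locally uniformly and with all derivatives in $\xi,\zeta,s$,*

$$1-b(\omega\xi,\omega^2s)\to h_0(\xi),\qquad S(\omega\xi,\omega\zeta)\to\beta(\xi)^2\beta(\zeta)^2Q(\xi,\zeta).$$

*Proof.* Lemma 2, (A5) and analyticity in $z$ bound all the derivatives. It therefore suffices to prove pointwise convergence, which we do by the classical argument of homogenization [13].

For $k=\omega\xi$ write $\mathcal G\Phi e^{ik\cdot x}=\omega^{-1}e^{ik\cdot x}\mathsf u$, with $\mathsf u$ stationary. Let $\tau_j$ be the shifts of the configuration, and put $\partial_j=\omega^{-1}(e^{ik_j}\tau_j-1)$. Then for every test function $f$,

$$\mathcal E(f,\mathsf u):=\sum_j\mathbb E\,K_{e_j}\overline{\partial_jf}\,\partial_j\mathsf u+\mathbb E\,\bar f(W-s)\mathsf u=w(\xi)\,\mathbb E\bar f .$$

Here $W$ represents $\omega^{-2}\Phi^2$, so $0\le W\le4$ and $W1=w(\xi)^2$. The form $\mathcal E$ is coercive as in (A2), so $\mathsf u$ and $\partial\mathsf u$ are bounded in $L^2$.

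Any weak limit of $\mathsf u$ is shift invariant, hence a constant $\beta'$. The corresponding limit of $\partial\mathsf u$ is a gradient field of mean $i\beta'\xi$. Testing with $\omega f$ identifies it as $i\beta'F_\xi$. Testing with 1 gives $\beta'=\beta(\xi)$. Thus $b=w\,\mathbb E\mathsf u\to w\beta=1-h_0$.

Next take $\mathsf u_f=\beta(1+i\omega f)$ with $f$ real. Expanding and using the equation,

$$\mathcal E(\mathsf u-\mathsf u_f,\mathsf u-\mathsf u_f)\to\beta^2\Big[\sum_j\mathbb EK_{e_j}(\xi_j+\tau_jf-f)^2-v^2|\xi|^2\Big].$$

The bracket tends to zero as $\xi_j+\tau_jf-f$ approaches $F_\xi(e_j)$. Hence $\sum_xu_{e_j}(x)e^{ik\cdot x}=\partial_j\mathsf u$ converges strongly in $L^2$ to $i\beta F_\xi(e_j)$. By Lemma 2(c) it also converges in $L^4$. Inserting this in $V_e=\mathbb E[D_e|\mathcal F_e]$ gives the limit of $S$. ∎

From now on $z=\omega^2(s+i\delta)$ with $\delta>0$ small. Define the shell

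$$\mathcal N=\{k:\ |v^2|k/\omega|^2-s|\le\tfrac14\}.$$

On $\mathcal N$ we have $w=2$, and $\partial_sb\to\beta^2>0$. Expanding in $\delta$, with $h(k)=1-b(k,\omega^2s)$ real, we get

$$|1-b(k,z)|\asymp|h(k)|+\delta,\qquad{\rm Im}\,b(k,z)\ge c\delta\ \text{ on }\mathcal N.\tag{A6}$$

By Lemma 2(a,b), the means and covariances of the entries of $B$ in a box differ negligibly from those on $\mathbb Z^d$. Let $O$ be deterministic with $O|q\rangle=o(q)|q+p\rangle$, and let $V^\#$ denote $V$ or $V^*$. For $\delta\ge\omega^{d+1}$,

$$\mathbb E[V^\#OV]\,|k\rangle=\int_q\big[S(k,q)+O(\delta+|p|/\omega)\big]\,o(q)\ |k+p\rangle .\tag{A7}$$

Indeed, by stationarity and the orthogonality of the $V_e$, the bracket is $\sum_j\mathbb E[\hat V^\#_{e_j}(k+p,q+p)\hat V_{e_j}(q,k)]$ up to a negligible error. By (A5) and analyticity, this is Lipschitz in $\delta$ and $p/\omega$.

## Appendix B: The Resolvent Bound and Theorem 1

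Put $\delta_0=1/(\omega\ell_L)$ and $A=P(|h|+\delta_0)^{-1/2}$. Inverses are taken on the range of $P$.

For $r\le L$ we also need a weight $\rho_r\ge0$ such that $\rho_r\ge1$ on $|x|\le4r$, and $0\le\hat\rho_r\le Cr^d$ with support in $|p|\le1/r$. To build it, square a Schwartz function with an even, nonnegative, narrowly supported transform, then rescale and periodize.

**Lemma 4.** *For every ball $\mathcal B$ of radius $r\ge1/\omega$,*

$$\|A\|_{2\to\infty}^2\prec\omega^d,\qquad\|1_{\mathcal B}A\|^2\prec\omega r,\qquad\|A\|_{2\to4}^4\prec\omega^d\delta_0^{\theta-2}.$$

*Proof.* Split the wave vectors into $O(\log\omega^{-1})$ dyadic sets $|h|+\delta_0\asymp\lambda$. It suffices to show that a normalized $f=Pf$ with spectrum in $\{|h|\le\lambda\}$, $\lambda\ge\delta_0$, obeys

$$\|f\|_\infty^2\le C\omega^d\lambda,\qquad\|1_{\mathcal B}f\|^2\le C\omega r\lambda,\qquad\|f\|_4^4\le C\omega^d\lambda^\theta .$$

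For $\lambda\ge c$ these are immediate. For small $\lambda$, Lemma 3 shows that the spectrum lies in a nearly spherical shell of radius $\asymp\omega$ and thickness $C\omega\lambda\ge1/L$.

The first bound follows by counting wave vectors. The second is trivial for $r>L$. For $r\le L$, Schur's test applied to $\rho_r$ in Fourier space gives $Cr^d\cdot r^{1-d}\omega\lambda$.

For the third, regard $f$ as a trigonometric polynomial on $\mathbb R^d$. Multiply it by a cutoff at scale $L$ whose transform is supported in $|p|\le1/L$. This thickens the shell by a constant factor at most. Apply (F5) on each level surface of $h$, and Cauchy–Schwarz across the surfaces. Lattice norms of band-limited functions are bounded by their continuum norms, so

$$\|f\|_n\le C\omega^{d(1/2-1/n)}\lambda^{1/2},\qquad n\ge2(d+1)/(d-1).$$

For $d\ge3$ take $n=4$. For $d=2$ take $n=6$ and use $\|f\|_4^4\le\|f\|_2\|f\|_6^3$. ∎

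**Lemma 5.** *For $\omega^{d+1}\le\delta\le\delta_0$, we have $\|A^{-1}R(z)A^{-1}\|\prec\delta_0/\delta$.*

*Proof.* Fix a small $\epsilon'>0$ and put $\delta_1=\omega^{-\epsilon'}\delta_0$. Define $z_1$ and $A_1$ with $\delta_1$ in place of $\delta$ and $\delta_0$.

We apply (F4) to $X=A_1B(z_1)A_1$. By (A2), $\sum_eu_eu_e^*=\Phi\mathcal G\nabla^*\nabla\mathcal G^*\Phi$ is bounded. By Lemmas 2 and 4, $\|A_1u^e_e\|\le\|A\|_{2\to\infty}\|u_e^e\|_1\prec\omega^{d/2}$. Since $D_e$ has rank one,

$$\Big\|\sum_e(X-X^e)(X-X^e)^*\Big\|\le C\|A_1\|^2\max_e\|A_1u_e^e\|^2\prec\frac{\omega^d}{\delta_1}\le\omega^{\epsilon'}.$$

Hence $\|A_1VA_1\|\prec\omega^{\epsilon'/2}$. By (A6), the multiplier $A_1(1-\mathbb EB)A_1$ has modulus at least $c$. So (A3) gives $\|A_1^{-1}R(z_1)A_1^{-1}\|\le C$, except with negligible probability.

At $z_1$, the identity

$${\rm Im}\,R=({\rm Im}\,z)\,\Phi GG^*\Phi\tag{B1}$$

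then yields $\|A_1^{-1}\Phi G(z_1)\|^2\le C/\omega^2\delta_1$. Insert this in

$$G(z)=G(z_1)+(z-z_1)\,G(z_1)\,[1+(z-z_1)G(z)]\,G(z_1).$$

The bracket has norm at most $\delta_1/\delta$. Thus $\|A_1^{-1}R(z)A_1^{-1}\|\le C\delta_1/\delta$. Finally $A^{-1}\le A_1^{-1}$, and $\epsilon'$ is arbitrary. ∎

*Proof of Theorem 1.* Take $\delta=\delta_0$, and let $s$ run over a grid of spacing $\delta_0$ in $[\frac12,2]$. By Lemma 5 and (B1), $\|A^{-1}\Phi G(z)\|^2\prec1/\omega^2\delta_0$ at all grid points simultaneously.

Suppose that $\|\psi\|\le1$ and $\|(H-\omega^2s)\psi\|\le2\omega^2\delta_0$, and put $\varphi=\omega^{-1}\Phi\psi$. Writing $\psi=G(z)(H-z)\psi$, we find $\|A^{-1}\varphi\|^2\prec\delta_0$. Lemma 4 now gives

$$\|1_{\mathcal B}\varphi\|^2\prec r/\ell_L,\qquad\|\varphi\|_4^4\prec\omega^d\delta_0^\theta .\tag{B2}$$

A mode with eigenvalue $E$ satisfies $\psi=\omega\,\mathcal G(E)\Phi\varphi$. By Lemma 2(a),

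$$|\psi|\le C\,m*|\varphi| .\tag{B3}$$

Minkowski's inequality transfers (B2) to $\psi$, which proves (2) and (3).

On $\mathbb Z^d$ take $L=\lceil\omega^{-d-3}\rceil$. Multiply the mode by a cutoff equal to 1 on $|x|\le L/8$ and to 0 beyond $L/4$. This changes the eigenvalue equation by $O(1/L)\le\omega^2\delta_0$, so (B2) applies in the box centered at the origin. On $|x|\le L/16$ the cutoff changes $\varphi$ negligibly. Hence (B3) gives (2) for $r\le\ell$, and larger $r$ is trivial. The Borel–Cantelli lemma along $\omega=2^{-n}$ completes the proof. ∎

## Appendix C: The Self-Energy and Theorem 3

Take $L=\lceil\omega^{-10d}\rceil$, so that $\delta_0=\omega^d$. Let $\omega^{d+1/100}\le\delta\le\omega^d$ and $\nu=\omega^{-1/50}$. For an allowed wave vector $|p|\le1/\ell$ put

$$T=\omega^dR^*e^{ip\cdot x}R .$$

In this appendix $O,O_1,O_2,\dots$ denote members of the family $\{R,R^*,T\}$, and $\bar O=\mathbb EO$.

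By Lemma 5 and $\|A\|^2\le\omega^{-d}$, each member equals $AXA$ with $\|X\|\prec\nu$. Lemma 4 therefore gives

$$O_{xy}\prec\nu\omega^d,\qquad\|O\|\prec\nu\omega^{-d},\qquad\sum_y\big(|O_{xy}|^4+|O_{yx}|^4\big)\prec\nu^4\omega^{2d+1}.\tag{C1}$$

For a second configuration, marked by a tilde, put $D=B-\tilde B$. From (A3),

$$R-\tilde R=RD\tilde R,\qquad R^*-\tilde R^*=R^*D^*\tilde R^*,\qquad T-\tilde T=TD\tilde R+R^*D^*\tilde T .\tag{C2}$$

So $O-\tilde O$ is always a sum of at most two terms $O_1D^\#\tilde O_2$.

### 1. Concentration

Let $Z_{xy}=\sum_O(|O_{xy}|+|O_{yx}|)$. Use (C2) with the two configurations exchanged, together with (A5) and (C1). This gives

$$\sum_xm_e(x)|O^e_{xy}|\prec(1+\nu\omega^d)\,(Zm_e)(y).$$

A second use of (C2) gives $O_{xy}-O^e_{xy}\prec(Zm_e)(x)\,(Zm_e)(y)$. By Cauchy–Schwarz, Young's inequality and (C1), the sum over $e$ of the squares is $\prec\nu^4\omega^{2d+1}$. Hence (F4) yields

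$$O_{xy}-\bar O_{xy}\prec\nu^2\omega^{d+1/2}.\tag{C3}$$

### 2. Decoupling

The increment $V_e$ averages to zero over $K_e$, while $O^e$ does not depend on $K_e$. Therefore $\mathbb E[OV]=\sum_e\mathbb E[(O-O^e)V_e]$. We claim that each term arising from (C2) satisfies, in operator norm,

$$\sum_e\mathbb E[O_1D_e^\#O_2^eV_e]=\bar O_1\,\mathbb E[V^\#\bar O_2V]+O(\omega^{2/5}).\tag{C4}$$

First we replace $O^e_2$ by $\bar O_2$. By (A5) and (C3), the kernel of $D^\#_e(O^e_2-\bar O_2)V_e$ is $\prec\nu^2\omega^{d+1/2}m_e(x)m_e(y)$. The kernel $\sum_em_e(x)m_e(y)$ defines a bounded operator. The error is therefore $\prec\|O_1\|\,\nu^2\omega^{d+1/2}\prec\nu^3\omega^{1/2}$.

We are left with $\sum_e\mathbb E[O_1Y_e]$, where $Y_e=D_e^\#\bar O_2V_e$ has kernel $\prec\nu\omega^dm_e(x)m_e(y)$. Put $r=\omega^{-1-1/(4d)}$. For each $e$, let the tilde mean that all springs within $3r$ of $e$ are drawn afresh.

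By Lemma 2(a,b), $Y_e$ is a function of $K'_e$ and of the original springs in that ball, up to a negligible error. So $\mathbb E[\tilde O_1Y_e]=\bar O_1\,\mathbb EY_e$ up to a negligible error. Also $\sum_e\mathbb EY_e=\mathbb E[V^\#\bar O_2V]$, because $B^e$ does not depend on $K_e$.

By (C2), the remainder consists of terms $O_3\sum_eD^\#\tilde O_4Y_e$. The entries of $D=V-\tilde V$ are $\prec\omega^{3d/2}$. By Lemma 2(b) they are negligible unless both sites lie within $4r$ of $e$. Apart from negligible terms, the kernel of $D^\#\tilde O_4Y_e$ is thus

$$\prec1_{|x-e|\le4r}\cdot r^d\omega^{3d/2}\cdot\nu\omega^d\cdot\nu\omega^dm_e(y).$$

Schur's test bounds the norm of the sum over $e$ by $\nu^2\omega^{3d/2}(\omega r)^{2d}$. After multiplication by $O_3$ the error is $\prec\nu^3\omega^{(d-1)/2}\le\nu^3\omega^{1/2}$. Since $\nu^3\omega^{1/2}=\omega^{0.44}$, this proves (C4).

### 3. The Dyson and Bethe–Salpeter equations

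By translation invariance, $\bar R|k\rangle=a(k)|k\rangle$ and $\bar T|k\rangle=\omega^dt(k)|k+p\rangle$. We have ${\rm Im}\,a\ge0$ by (B1). The factorization $AXA$ gives $\int|a|\prec\nu\omega^d$ and $\int|t|\prec\nu$. Define

$$\Sigma(k)=\int_qS(k,q)\,a(q),\qquad J(k)=1-b(k,z)-\Sigma(k).$$

Average (A3) and the identity $T(1-B)=\omega^dR^*e^{ip\cdot x}P$. Using (C2), (C4) and (A7), we obtain for $k$ in the range of $P$

$$J(k)\,a(k)=1+O(\omega^{2/5}),\tag{C5}$$

$$J(k)\,t(k)=\overline{a(k+p)}\Big[1+\int_qS(k,q)\,t(q)\Big]+O(\omega^{2/5-d}).\tag{C6}$$

We now evaluate $\Sigma$. The function $\Sigma(\omega\xi)$ and its $\xi$-derivatives are $\prec\nu\omega^d$, and ${\rm Im}\,\Sigma\ge0$. So $J(\omega\xi)\to h_0(\xi)$ in $C^2$, and ${\rm Im}\,J\le-c\delta$ on $\mathcal N$ by (A6). In particular $\int|J|^{-1}\le C\omega^d\log\omega^{-1}$.

By (C5) we may therefore replace $a$ by $1/J$ in $\omega^{-d}\Sigma$, with error $o(1)$. Replacing the sum by an integral costs a further $O(1/\omega L\delta^2)=o(1)$.

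On each ray through $\mathcal N$, write $1/J=(\log J)'/J'$ and integrate by parts. The function ${\rm Re}\,J$ has a single zero on this segment, with slope bounded below. Hence $\log J\to\log(h_0-i0)$ in $L^1$. Away from $\mathcal N$, $1/J$ converges uniformly. With Lemma 3 we conclude that, uniformly in $\xi$, $s$ and $\delta$,

$$\omega^{-d}\Sigma(\omega\xi)\to\Sigma_0(\xi)=\beta(\xi)^2\int\frac{d\zeta}{(2\pi)^d}\,\frac{\beta(\zeta)^2Q(\xi,\zeta)}{h_0(\zeta)-i0}.\tag{C7}$$

By (A1), $\Sigma_0$ is radial.

### 4. Proof of Theorem 3

Given $k$, choose $\omega=v|k|$. By Lemma 3, $b(k,\omega^2s)\to4/(5-s)$. So $b(k,E_k)=1$ for some $E_k=\omega^2(1+o(1))$.

Fix $\tau$ with $0<{\rm Im}\,\tau\le1$, and put $z=E_k+\omega^{d+2}\tau$. Then $1-b(k,z)=-\omega^d(\tau/4+o(1))$. Let $\sigma$ be the value of $4\Sigma_0$ at $s=1$, $|\xi|=1/v$.

We apply (C5) at the allowed wave vector $k'$ nearest to $k$. Moving from $k$ to $k'$ changes $b$ by $O(1/\omega L)$. By (F6), it changes $g$ by $O(L^{-1}({\rm Im}\,z)^{-2})$, and the box and $\mathbb Z^d$ values of $g(k',z)$ differ negligibly. Since $w=2$ on the shell, $a(k')=1+4\omega^2g(k,z)+o(1)$. Now (C5) and (C7) give

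$$\omega^{d+2}\,g(k,E_k+\omega^{d+2}\tau)\to\frac1{-\sigma-\tau}.$$

The right side is the Stieltjes transform of the Lorentzian with center $-{\rm Re}\,\sigma$ and half-width ${\rm Im}\,\sigma$. Convergence on an open set implies that $(\omega'^2-E_k)/\omega^{d+2}$ converges in law to this Lorentzian.

Set $\Omega^2=E_k-\omega^{d+2}{\rm Re}\,\sigma$. The half-width in frequency is then $\frac12\omega^{d+1}{\rm Im}\,\sigma$. On the sphere $v|\zeta|=1$ we have $\beta=1/2$, and near it $h_0\simeq(v^2|\zeta|^2-1)/4$. With (A1), and $\delta_{\rm D}$ the Dirac function,

$${\rm Im}\,\sigma=\pi\int\frac{d\zeta}{(2\pi)^d}\,Q(\xi,\zeta)\,\delta_{\rm D}(v^2|\zeta|^2-1)=\frac{\pi|\mathbb B^d|}{2(2\pi)^d}\,\frac{\chi^2}{v^d}.$$

This gives (4). ∎

## Appendix D: The Diffusion Bound and Theorem 2

We keep the setting of Appendix C, with $\delta=\omega^{d+1/100}$.

**Lemma 6.** *For every allowed $|p|\le1/\ell$,*

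$$\Big|\sum_ye^{ip\cdot y}\,\mathbb E|R_{y0}|^2\Big|\le\frac C\Delta,\qquad\Delta=\omega^{1/100}+\ell^2|p|^2 .\tag{D1}$$

*Proof.* The sum equals $\int t$. Put

$$\gamma={\rm Im}\,\Sigma,\qquad M=1/|J|,\qquad M_p=M(\cdot+p),\qquad f(k)=\int_qS(k,q)|t(q)|.$$

By (C7) and $\chi>0$, we have $\gamma\asymp\omega^d$ on $\mathcal N$. Hence $M\le C/(|{\rm Re}\,J|+\omega^d)$ and $\int M^2\le C$. Outside $\mathcal N$ and near its boundary, $M\le C$. Since $f\prec\nu$, Eqs. (C5) and (C6) give

$$|t|\le MM_p(1+f)+\omega^{1/3-d}M .\tag{D2}$$

We show that this inequality is a contraction. Let $k\in\mathcal N$.

On $\mathcal N$, (A6) gives ${\rm Im}(1/J)=M^2(\gamma+{\rm Im}\,b)\ge(1+c\,\omega^{1/100})\gamma M^2$. Also ${\rm Im}(1/J)\le{\rm Im}\,a+C\omega^{2/5}M$, by (C5). Integrate against $S(k,\cdot)$, and use $\gamma=\int S\,{\rm Im}\,a$ with ${\rm Im}\,a\ge0$. The result is

$$\int_{q\in\mathcal N}S(k,q)\,\gamma M^2\le(1-c\,\omega^{1/100})\,\gamma(k).\tag{D3}$$

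The same bound holds with $M_p$ in place of $M$. Indeed, a shift by $p$ changes $S\gamma$ by an amount $\prec\nu\omega^{2d}$, and the boundary of $\mathcal N$ contributes $O(\omega^{2d})$.

For $p\neq0$, let $\mathcal S$ be the set of $q$ with

$$C_1\omega^d\le{\rm Re}\,J(q)\le2C_1\omega^d,\qquad|q\cdot p|\ge c_1|q||p|.$$

By Lemma 3 and (A1), $S(k,\cdot)$ is bounded and its angular mean on the shell is bounded below. So $\int_{\mathcal S}S(k,\cdot)\ge c\,\omega^{2d}$ if $c_1$ is small.

The gradient of $J(\omega\xi)$ tends to the real radial vector $\nabla h_0$. Take $C_1$ large. On $\mathcal S$, the shift by $p$ then changes ${\rm Re}\,J$ by an amount between $c|p|/\omega$ and $\frac12{\rm Re}\,J$, and changes ${\rm Im}\,J$ by $o(|p|/\omega)$. Since $|J|\asymp\omega^d$ there, $|M-M_p|\ge c\,\omega^{-d}\ell|p|$. Consequently

$$\int_{q\in\mathcal N}S(k,q)\,\gamma\,(M-M_p)^2\ge c\,\ell^2|p|^2\,\gamma(k).$$

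Combine this with (D3) and $2MM_p=M^2+M_p^2-(M-M_p)^2$:

$$\int_{q\in\mathcal N}S(k,q)\,\gamma MM_p\le(1-c\Delta)\,\gamma(k).$$

Now let $f_*=\max_{\mathcal N}f/\gamma$, and integrate (D2) against $S(k,\cdot)$. The term $MM_p$, the last term, and the region outside $\mathcal N$ each contribute at most $C$. Hence

$$f(k)\le C+f_*(1-c\Delta)\gamma(k).$$

At the maximizing $k$ this gives $f_*\omega^d\le C/\Delta$. Integrating (D2) once more, we find $\int|t|\le C/\Delta$. ∎

*Proof of Theorem 2.* Put $r=\omega^{-1/400}\ell$. Summing (D1) against $\hat\rho_r$ gives

$$\sum_y\rho_r(y)\,\mathbb E({\rm Im}\,R_{y0})^2\le Cr^d\int_{|p|\le1/r}\frac{dp}\Delta\le C\,(r/\ell)^2\log\omega^{-1}.\tag{D4}$$

Since ${\rm Im}\,R=\Phi\,{\rm Im}\,G\,\Phi$, (F6) shows that the left side changes negligibly when the box is enlarged. So (D4) holds for every $L\ge\omega^{-10d}$.

Let $\psi_n$ be the modes, $E_n$ their eigenvalues, and $\varphi_n=\omega^{-1}\Phi\psi_n$. Then ${\rm Im}\,R=\sum_nc_n\varphi_n\varphi_n^T$ with $c_n\ge0$. In the window $|E_n-\omega^2s|\le\omega^2\delta$ we have $c_n\ge1/2\delta$. Furthermore,

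$$\sum_{x,y}\rho_r(x-y)({\rm Im}\,R_{xy})^2=\sum_{n,n'}c_nc_{n'}\sum_{x,y}\rho_r(x-y)\,(\varphi_n\varphi_{n'})(x)\,(\varphi_n\varphi_{n'})(y).$$

Every term $(n,n')$ is nonnegative, because $\hat\rho_r\ge0$.

Call $\psi_n$ confined if at least half its weight lies in a ball of radius $r$. By (B3), $\varphi_n$ then has weight at least $c$ in the concentric ball of radius $2r$. Each confined mode in the window thus contributes at least $c\,\delta^{-2}$ through the term $n'=n$.

Cover $[\omega^2/2,2\omega^2]$ by $O(1/\delta)$ windows. By (D4), the expected number of confined modes in this interval is at most

$$CL^d\delta\,(r/\ell)^2\log\omega^{-1}=C(\omega L)^d\,\omega^{1/200}\log\omega^{-1}.$$

Apply this at each frequency $2^{-j}\omega\ge\omega^{11/10}$. The condition $L\ge\omega^{-11d}$ allows it, and the corresponding radii are at least $r$.

Finally, $\alpha\nabla^*\nabla\le H\le\nabla^*\nabla$. By the min–max principle there are at least $c(\omega L)^d$ modes below $\omega$, and at most $C(\omega L)^d\omega^{d/10}$ below $2\omega^{11/10}$. The expected fraction of confined modes is therefore at most $C\omega^{1/200}\log\omega^{-1}$, which is below $\omega^{1/400}$ for small $\omega$. ∎
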